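\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ad}{\mathbb A}
\newcommand{\bH}{\mathbf H}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calO}{\mathcal O}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Mat}{\mathsf{M}}
\newcommand{\Qua}{\mathsf{Q}}
\newcommand{\Cy}{\mathsf{C}}
\newcommand{\Pol}{\mathsf{P}}
\newcommand{\Sp}{\mathsf{S}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Group resolutions and two--complexes]{Group resolutions and two--complexes: Wall's D(2) problem for space form groups and metacyclic groups}
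\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
An auxiliary generator, subject to a Baumslag--Solitar relation, is used to deform a balanced presentation of a finite group. The second homotopy modules of the deformed presentations run along $\ell$--adic horocycles, and a mixing argument shows that they reach every algebraic homotopy type. As a consequence, Wall's D(2) problem has a positive answer for all finite metacyclic groups, in particular for all generalized quaternion groups, and for the fundamental groups of all three--dimensional spherical space forms. The same is proved for all groups of cohomological period four outside one of Milnor's families.
\end{abstract}

\maketitle

\section{Introduction}

A finite presentation of a group $G$ determines a finite $2$--complex, and the cellular chains of its universal covering form an exact sequence
\[
C_2\longrightarrow C_1\longrightarrow C_0\longrightarrow\Z\longrightarrow0
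\]
with $C_i$ finitely generated and free over $\Z G$. This passage from cells to resolutions is especially useful for groups acting freely on spheres. For the groups acting freely and linearly on $\Sp^3$, the construction of explicit resolutions from equivariant cell structures was completed by Chiriv\`\i\ and Spreafico \cite{CS}, who treated the generalized binary tetrahedral groups by means of orbit polytopes.

The converse question is whether every such exact sequence comes, up to chain equivalence, from a presentation. This is the algebraic form of the D(2) problem, posed by Wall in 1965 \cite{Wal1}. A connected finite complex $X$ is a \emph{D(2) complex} if $H_i(\widetilde X;\Z)=0$ for $i>2$ and $H^3(X;M)=0$ for every local system $M$. A group has the \emph{D(2) property} if every D(2) complex with that fundamental group is homotopy equivalent to a finite $2$--complex. Counterexamples with infinite fundamental group were announced in 2026 (see \cite{Ope}, \cite{BBMN} and \cite{Iva}). For finite groups the problem is open.

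Among finite groups, those of cohomological period four have received the most attention, since for them the problem governs the cell structure of Poincar\'e $3$--complexes \cite{Wal2}. The generalized quaternion groups $\Qua_{4n}$ have been candidates for a counterexample since the work of J.~M.~Cohen \cite{Coh} (see also \cite{Joh2}). Their group rings have many stably free modules, so that the number of algebraic homotopy types to be realized grows faster than exponentially in $n$ \cite{Nic2}, while few presentations were available. The D(2) property of $\Qua_{4n}$ was proved by Johnson for $n\leq5$ \cite{Joh1,Joh2}, by Nicholson for $n=7$ \cite{Nic1} using a presentation of Mannan and Popiel \cite{MP}, and by Hofmann and Nicholson for $n=6,8$ \cite{HN}. The last two authors conjecture that it holds for every $n$, and leave it undecided for $\Qua_{36}$. The groups of period four with at most two one--dimensional quaternionic representations are studied in \cite{Nic1}. The property is also known for finite abelian groups, by work of Browning, and for the finite subgroups of $\mathsf{SO}(3)$ \cite{Ham}. For the metacyclic groups $\Cy_p\rtimes\Cy_q$ it has been obtained under arithmetic hypotheses (see the monograph \cite{Joh3}, and \cite{ES}).

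\smallskip

Here we prove that \emph{every finite metacyclic group has the D(2) property} (Theorem \ref{theorem_metacyclic}). This includes all the groups $\Qua_{4n}$. We also prove that \emph{every finite group of cohomological period four has the D(2) property, except possibly for Milnor's groups $\Qua(8a,s_1,s_2)$ with $a$ odd and at least two of $a,s_1,s_2$ greater than $1$, and their products with cyclic groups of coprime order} (Theorem \ref{theorem_period_four}). We do not decide the problem for this last family. None of its members acts freely and linearly on $\Sp^3$, so \emph{the D(2) property holds for the fundamental group of every three--dimensional spherical space form}.

The presentations we use are explicit. For $\Qua_{4n}$, every D(2) complex of minimal Euler characteristic is homotopy equivalent to the complex of
\[
\langle x,y,z~|~yxy^{-1}=x^{-1},\ xz^bx^{-1}=z^{b+1},\ y^2=z^{b(b+1)}\,yz^{b(b+1)v}y^{-1}\,x^n\rangle
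\]
for some $b\geq1$ and some multiple $v$ of $2b+1$. The generator $z$ is trivial in this group, for a reason which does not depend on the size of $b$ and $v$. Its Fox derivatives, on the other hand, do depend on $b$ and $v$. If a high power of a prime $\ell$ divides an eigenvalue of $bx-(b+1)$ in a quaternionic representation then, as $v$ varies, the second homotopy module runs through a long piece of a horocycle in the tree of $\SL_2(\Q_\ell)$. A long enough piece meets every ideal class that has to be realized. Thus no classification of stably free modules is needed.

Several ingredients come from earlier work. The comparison of complexes by localization and torsion is Browning's method (see \cite{Bro} and \cite{GL}), and the balanced presentations of metacyclic groups from which we start are those of Wamsley \cite{Wam} and Beyl \cite{Bey}. Unimodular rows over the group ring of the Klein bottle group were related to the D(2) problem in \cite{HM}. The use of $\ell$--adic dynamics to reach all ideal classes of a definite quaternion order is familiar in number theory (see for example \cite{Vat}). What is new is the family of presentations, and the fact that it realizes horocycles.

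\smallskip

The material is arranged in two parts. The first one develops the method. Section \ref{section_preliminaries} recalls algebraic $2$--complexes, and Section \ref{section_local} gives an adelic criterion for two of them to be equivalent. Section \ref{section_horocycles} contains the statement we need on horocycles, and Section \ref{section_presentations} introduces the presentations. These are combined in Section \ref{section_realization}, where the main realization theorem is proved.

In the second part we apply this theorem, to metacyclic groups in Section \ref{section_metacyclic} and to groups of period four in Section \ref{section_period_four}. The latter ends with the consequences for space forms, exotic presentations and Poincar\'e complexes.

\section{Preliminaries about algebraic 2--complexes}\label{section_preliminaries}

Throughout, $G$ is a non-trivial finite group (for the trivial group the D(2) property is classical), $\Lambda=\Z G$, and $\epsilon:\Lambda\to\Z$ is the augmentation. Modules are left modules. For a prime $\ell$ we write $M_\ell=\Z_\ell\otimes M$.

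An \emph{algebraic $2$--complex} is a complex $C=(C_2\to C_1\to C_0)$ of finitely generated free $\Lambda$--modules with $H_1(C)=0$, together with an identification $H_0(C)=\Z$. We put
\[
J(C)=H_2(C),\qquad \chi(C)=\rank C_0-\rank C_1+\rank C_2.
\]
Two such complexes are \emph{equivalent} if there is a chain homotopy equivalence between them inducing the identity of $\Z$. A finite presentation $\calP$ of $G$ gives an algebraic $2$--complex $C(\calP)$, whose second boundary map is the matrix of Fox derivatives of the relators. We call $C$ \emph{realizable} if it is equivalent to some $C(\calP)$.

Taking chains on the universal covering gives a bijection between the homotopy types of D(2) complexes with fundamental group identified with $G$ and the chain homotopy types of algebraic $2$--complexes (see \cite{Joh1} and \cite[Theorem 2.1]{Nic1}). Hence $G$ has the D(2) property if every algebraic $2$--complex is realizable, and this is what we shall prove.

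Since $\Q G$ is semisimple, we have
\begin{equation}\label{equation_rational}
(\Q\otimes J(C))\oplus\Q\simeq(\Q G)^{\chi(C)}.
\end{equation}
The group $H_2(\Z\otimes_\Lambda C)$ is free abelian of rank $\chi(C)-1$ and maps onto $H_2(G;\Z)$. So $\chi(C)\geq1$, and $\chi(C)\geq2$ if $H_2(G;\Z)\neq0$.

The exact sequence $0\to J(C)\to C_2\to C_1\to C_0\to\Z\to0$ has a class $\kappa(C)\in H^3(G;J(C))$. The following fact goes back to Mac Lane and Whitehead \cite{MW}.

\begin{lem}\label{lemma_k_invariant}
If an isomorphism $\varphi:J(C)\to J(C')$ sends $\kappa(C)$ to $\kappa(C')$, then $C$ and $C'$ are equivalent.
\end{lem}
\begin{proof}
Let $g:C\to C'$ be any chain map inducing the identity of $\Z$. The group $H^3(G;J(C'))$ is the quotient of $\Hom_\Lambda(J(C),J(C'))$ by the maps which extend to $C_2$. In this quotient $\varphi$ represents $\varphi_*\kappa(C)$ and $H_2(g)$ represents $\kappa(C')$. So $\varphi-H_2(g)$ extends to a map $C_2\to J(C')$. Adding it to $g$ in degree $2$ gives a quasi-isomorphism of free complexes.
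\end{proof}

We shall vary one relator of a presentation while keeping the others fixed. Let $\calQ$ be a finite presentation of a group $B$ with a surjection $B\to G$, and let $N$ be the abelianization of its kernel, a $\Lambda$--module. The chain complex $C(\calQ)$ of the corresponding $G$--covering has first homology $N$. A word $\rho$ which is trivial in $G$ has a class $[\rho]\in N$, represented by the cycle $\partial\rho$ of its Fox derivatives. If $\calQ\cup\rho$ is obtained by adding the relator $\rho$, then the kernel of the map from the group it presents onto $G$ has abelianization $N/\Lambda[\rho]$.

Finally, a simple factor of $\Q G$ is called \emph{quaternionic} if it is a totally definite quaternion algebra. Such a factor is a division algebra with totally real centre, and its elements of finite order have reduced norm $1$.

\section{Local equivalences and torsion}\label{section_local}

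This section is a version of Browning's theory, arranged so as to keep track of the quaternionic factors. Let $S$ be the set of primes dividing $|G|$, let $R\subseteq\Q$ be the ring of fractions with denominator prime to $|G|$, and write $M_S=R\otimes M$. The ring $\Lambda_S$ and its matrix rings are semilocal. Hence they have stable range one, and every element of $K_1(\Lambda_S)$ is the class $[w]$ of a unit $w$ (see \cite{Bas}).

A \emph{local equivalence} $f:C\to C'$ of algebraic $2$--complexes is a chain homotopy equivalence $C_S\to C'_S$ inducing the identity of $R$. We regard its Whitehead torsion $\tau(f)$ \cite{Mil2} as an element of $K_1(\Lambda_S)$ modulo the image of $K_1(\Lambda)$. In this way it does not depend on the bases of $C$ and $C'$. Torsion is additive under composition, and we call $f$ \emph{simple} if $\tau(f)=0$.

\begin{lem}\label{lemma_existence}
If $\chi(C)=\chi(C')$, there is a local equivalence $C\to C'$.
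\end{lem}
\begin{proof}
Let $g,g':F\to M$ be two surjections from a finitely generated free $\Lambda_S$--module. Choose $\theta,\theta'\in\End(F)$ with $g'\theta=g$ and $g\theta'=g'$. By stable range one, $\theta+(1-\theta\theta')\psi$ is invertible for some $\psi$. Since $g'(1-\theta\theta')=0$, the composite of this automorphism with $g'$ is $g$.

After adding elementary contractible complexes, $C$ and $C'$ have the same rank in each degree. The remark above, applied in degrees $0,1,2$ in turn, then gives an isomorphism $C_S\to C'_S$ over the identity of $R$.
\end{proof}

Now fix $C'$, and put $J'=J(C')$ and $V=\Q\otimes J'$. Endomorphisms of $V$ act on the right. Let $\bH$ be the algebraic group over $\Q$ of the elements of reduced norm $1$ in $\End_{\Q G}(V)$. It is a product of groups $\bH_A$ indexed by the simple factors $A$ of $\Q G$. A local equivalence $f:C\to C'$ maps $J(C)$ isomorphically onto a lattice $L(f)\subseteq V$, and $L(f)_\ell=J'_\ell$ for all $\ell\in S$ and for almost all other primes.

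\begin{lem}\label{lemma_index}
Let $f:C\to C'$ be a local equivalence, with $\tau(f)=[w]$.
\begin{itemize}
\item[i)] If $f$ is simple, then for each $\ell\notin S$ there is $h_\ell\in\bH(\Q_\ell)$ with $L(f)_\ell=J'_\ell h_\ell$.
\item[ii)] If $\chi(C')=1$, then $\epsilon(w)=\pm1$.
\end{itemize}
\end{lem}
\begin{proof}
For $\ell\notin S$ the ring $\Lambda_\ell$ is a product of matrix rings over complete discrete valuation rings. So $C_\ell$ and $C'_\ell$ are chain equivalent to their homology, and $J(C)_\ell\simeq J'_\ell$. Thus there is a chain equivalence $g:C'_\ell\to C_\ell$ inducing the identity of $\Z_\ell$. The composite of $g$ and $f$ is a self-equivalence of $\Q_\ell\otimes C'$. It is the identity on $H_0$, and on $H_2$ it is an automorphism $h_\ell$ with $J'_\ell h_\ell=L(f)_\ell$. Over a semisimple ring the torsion of a self-equivalence can be computed on homology. Therefore $[h_\ell]=[w]$ in $K_1(\Q_\ell G)$ modulo the image of $K_1(\Lambda_\ell)$.

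If $f$ is simple, the reduced norm of $h_\ell$ is a unit in each simple factor. It is then the reduced norm of an automorphism of $J'_\ell$, by which we may correct $h_\ell$. This proves i). If $\chi(C')=1$, then $V$ has no trivial summand, so $\epsilon(w)$ is an $\ell$--adic unit for every $\ell\notin S$. It is also a unit of $R$, and ii) follows.
\end{proof}

Let $\Ad$ be the ring of finite adeles of $\Q$. We fix a compact open subgroup $U=\prod_AU_A$ of $\bH(\Ad)$, so small that it preserves every $J'_\ell$ and acts trivially on $J'/|G|J'$.

\begin{pro}\label{proposition_criterion}
Let $f:C\to C'$ be a local equivalence. Suppose that $h\in\bH(\Ad)$ satisfies $h_\ell=1$ for $\ell\in S$ and $L(f)_\ell=J'_\ell h_\ell$ for all $\ell$. If $\chi(C')=1$, suppose also that the component $h_A$ lies in $U_A\bH_A(\Q)$ for every quaternionic factor $A$. Then $C$ and $C'$ are equivalent.
\end{pro}
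\begin{proof}
By \eqref{equation_rational}, the factor of $\End_{\Q G}(V)$ indexed by $A$ is a totally definite quaternion algebra only if $\chi(C')=1$ and $A$ is quaternionic. In all other cases $\bH_A(\Q)$ is dense in $\bH_A(\Ad)$, by strong approximation \cite[Theorem 7.12]{PR}. Hence $h\in U\gamma$ for some $\gamma\in\bH(\Q)$, and so $L(f)=J'\gamma$.

Since $h_\ell=1$ for $\ell\in S$, the element $\gamma^{-1}$ is an automorphism of $J'_S$ congruent to the identity modulo $|G|$. It therefore acts trivially on $H^3(G;J'_S)=H^3(G;J')$. The map induced by $f$ sends $\kappa(C)$ to $\kappa(C')$. So Lemma \ref{lemma_k_invariant} applies to the isomorphism $J(C)\to J'$ given by $f$ followed by $\gamma^{-1}$.
\end{proof}

In particular we recover two results of Browning.

\begin{cor}\label{corollary_browning}
If $\chi(C')\geq2$ and there is a simple local equivalence $C\to C'$, then $C$ and $C'$ are equivalent. If $C$ is realizable, so is every $C'$ with $\chi(C')>\chi(C)$.
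\end{cor}
\begin{proof}
The first claim follows from Lemma \ref{lemma_index} and Proposition \ref{proposition_criterion}. For the second, add trivial relators to a presentation realizing $C$ until the Euler characteristic is $\chi(C')$. The new complex has a summand $\Lambda$ in degree $2$, so it has local self-equivalences of arbitrary torsion. By Lemma \ref{lemma_existence} it admits a simple local equivalence to $C'$.
\end{proof}

At the minimal Euler characteristic, the torsion will be corrected by one of the next two lemmas.

\begin{lem}\label{lemma_relator}
Suppose that $\calQ\cup\rho$ and $\calQ\cup\rho'$ both present $G$, and that $[\rho']=w[\rho]$ in $N_S$ for a unit $w$ of $\Lambda_S$. Then there is a local equivalence $C(\calQ\cup\rho')\to C(\calQ\cup\rho)$ with torsion $[w]$.
\end{lem}
\begin{proof}
We have $\partial\rho'=w\,\partial\rho+\partial\eta$ for some $\eta\in C_2(\calQ)_S$. Let $\sigma$ and $\sigma'$ be the cells of $\rho$ and $\rho'$. Extend the identity of $C(\calQ)_S$ by $\sigma'\mapsto w\sigma+\eta$.
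\end{proof}

We say that $G$ has \emph{period four} if its cohomological period divides $4$.

\begin{lem}\label{lemma_period_four}
If $G$ has period four and $\chi(C)=\chi(C')=1$, there is a simple local equivalence $C\to C'$.
\end{lem}
\begin{proof}
By Lemmas \ref{lemma_existence} and \ref{lemma_index}, it is enough to find a local self-equivalence of $C$ with torsion $[w]$ for each unit $w$ with $\epsilon(w)=1$.

By Swan's theorems \cite{Swa1,Swa2} there is an exact sequence
\[
0\to R\to F_3\to F_2\to F_1\to F_0\to R\to0
\]
with $F_i$ finitely generated and free over $\Lambda_S$. Put $\Sigma=\sum_{g\in G}g$. Schanuel's lemma shows that $J(C)_S$ is stably isomorphic to $F_3/R$, and its dual shows that $F_3/R$ is stably isomorphic to $\Lambda_S/R\Sigma$. Free summands cancel over a ring of stable range one. Comparing ranks, we find $J(C)_S\simeq\Lambda_S/R\Sigma$.

Let $j\in J(C)_S$ correspond to $1$. Since $\Sigma(w-1)=0$, there is a homomorphism $J(C)_S\to\Lambda_S$ sending $j$ to $w-1$. It extends to $\lambda:(C_2)_S\to\Lambda_S$, because $\operatorname{Ext}^1_{\Lambda_S}(-,\Lambda_S)$ vanishes on lattices. The endomorphism $c\mapsto c+\lambda(c)j$ of $(C_2)_S$ is invertible with class $[1+\lambda(j)]=[w]$. Together with the identity in degrees $0$ and $1$ it is the required map.
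\end{proof}

\section{Horocycles in definite quaternion algebras}\label{section_horocycles}

In this section $A$ is a totally definite quaternion algebra, and $\bH_A$ is its group of elements of reduced norm $1$, viewed over $\Q$. We fix a prime $\mathfrak l$ of the centre of $A$ together with an isomorphism $A_{\mathfrak l}\simeq\Mat_2(\Q_\ell)$, so that $\SL_2(\Q_\ell)$ is a direct factor of $\bH_A(\Ad)$. We write
\[
E(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
The point of the next statement is that $\nu$ depends neither on $h$ nor on $g$.

\begin{pro}\label{proposition_horocycle}
For every compact open subgroup $U_A$ of $\bH_A(\Ad)$ there is an integer $\nu\geq1$ with the following property. For all $h\in\bH_A(\Ad)$ and $g\in\GL_2(\Z_\ell)$ there is $t\in\ell^{-\nu}\Z_\ell$ such that
\[
gE(t)g^{-1}h\in U_A\bH_A(\Q).
\]
\end{pro}
\begin{proof}
Shrinking $U_A$, we assume that it is the product of a principal congruence subgroup $U_{\mathfrak l}$ of $\SL_2(\Z_\ell)$, of level at least $\ell$, and of a subgroup supported away from $\mathfrak l$. The space $\Omega=\bH_A(\Ad)/\bH_A(\Q)$ is compact and has an invariant probability measure. So $U_A$ has finitely many orbits on $\Omega$, all open and of positive measure.

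The functions in $L^2(\Omega)$ fixed by $\SL_2(\Q_\ell)$ form a closed $\bH_A(\Ad)$--stable subspace, in which the locally constant functions are therefore dense. By strong approximation $\SL_2(\Q_\ell)\bH_A(\Q)$ is dense in $\bH_A(\Ad)$, so this subspace consists of the constants. The Howe--Moore theorem \cite{HoM} states that the matrix coefficients of a unitary representation of $\SL_2(\Q_\ell)$ without non-zero fixed vectors vanish at infinity. Hence there is $i\geq1$ such that $a=\diag(\ell^i,\ell^{-i})$ satisfies $aO\cap O'\neq\varnothing$ for all $U_A$--orbits $O$ and $O'$. We take $\nu=2i$.

Every element of $U_{\mathfrak l}$ is an upper triangular element of $U_{\mathfrak l}$ times some $E(t)$ with $t\in\Z_\ell$. Conjugation by $a$ maps the upper triangular elements of $U_{\mathfrak l}$ into $U_{\mathfrak l}$, so
\[
aU_Aa^{-1}\subseteq U_A\,E(\ell^{-\nu}\Z_\ell).
\]
Given $\omega,\omega'\in\Omega$, the choice $O=U_Aa^{-1}\omega$ and $O'=U_A\omega'$ now gives $t\in\ell^{-\nu}\Z_\ell$ with $E(t)\omega\in U_A\omega'$.

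Multiplying $g$ on the right by a diagonal matrix of $\GL_2(\Z_\ell)$, we may assume that $g\in\SL_2(\Z_\ell)$. We conclude by taking for $\omega$ and $\omega'$ the classes of $g^{-1}h$ and $g^{-1}$, since $g$ normalizes $U_A$.
\end{proof}

\section{Presentations with an auxiliary generator}\label{section_presentations}

Let $p\neq q$ be coprime non-zero integers, let $n\geq1$, and put $d=|q-p|$. For an integer $k$ consider the group
\begin{equation}\label{equation_base}
G(k)=\langle x,y~|~yx^py^{-1}=x^q,\ y^n=x^k\rangle.
\end{equation}
For an integer $b\geq1$ we set
\[
u=(b(b+1))^{\max(|p|,|q|)^{n+1}},\qquad D=(b+1)^d-b^d,
\]
and for an integer $v$ we define the balanced presentation
\[
\calP(k,b,v)=\langle x,y,z~|~yx^py^{-1}x^{-q},\ \ xz^bx^{-1}z^{-b-1},\ \ z^u\,yz^{uv}y^{-1}\,x^ky^{-n}\rangle.
\]

We shall use two elementary remarks. First, suppose that $g$ has finite order and that $g^i$ is conjugate to $g^j$, with $i$ and $j$ coprime. Then $g^i$ and $g^j$ have the same order, so the order of $g$ is prime to $ij$ and the conjugating element normalizes $\langle g\rangle$. Second, suppose that $g$ has infinite order. The elements $h$ such that $hg^ih^{-1}=g^j$ for some non-zero $i,j$ form a subgroup, on which $\Delta_g(h)=j/i$ is a homomorphism to $\Q^*$. It does not change when $g$ is replaced by a non-trivial power.

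\begin{pro}\label{proposition_collapse}
The group $\Gamma$ presented by $\calP(k,b,v)$ is a semidirect product $\langle z\rangle\rtimes G(k)$. The order of $z$ in $\Gamma$ divides $D$ and is prime to $v$.
\end{pro}
\begin{proof}
Put $\beta=(b+1)/b$, $x'=yxy^{-1}$ and $z'=yzy^{-1}$. The second relation gives $x^jz^ix^{-j}=z^{i\beta^j}$ whenever $(b(b+1))^{|j|}$ divides $i$, and the same holds for $x'$ and $z'$. The other two relations say that $x'^p=x^q$ and that the element
\[
c=z^uz'^{uv}
\]
is equal to $y^nx^{-k}$.

\noindent{\bf Step 1.} We show that $z$ has finite order. Let $i=qp^n$ and $j=q^{n+1}$. Then $cx^ic^{-1}=x^j$, that is,
\[
z'^{uv}x^iz'^{-uv}=z^{-u}x^jz^u.
\]
Since $x^i=x'^{p^{n+1}}$, the choice of $u$ allows us to move the powers of $x$ to the right on both sides. We get
\begin{equation}\label{equation_syllables}
z^{t}=z'^{t'}(x^q)^{p^n-q^n},
\end{equation}
where $t=u(\beta^j-1)\neq0$ and $t'$ are integers.

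Suppose that $z$, and so $z'$, has infinite order. We have $\Delta_{z'}(x^q)=\beta^p$. By \eqref{equation_syllables}, $\Delta_{z'}$ is defined at $z^t$, where its value is $\beta^{p(p^n-q^n)}$. Now $x^q$ conjugates $(z^t)^u$ to $(z^t)^{u\beta^q}$, and $\beta^q\neq1$. Applying $\Delta_{z'}$, we see that this value must be $1$, so $p^n=q^n$. Then \eqref{equation_syllables} reads $z^t=z'^{t'}$, whence $\Delta_z=\Delta_{z'}$. This is impossible, because $\Delta_z(x^q)=\beta^q\neq\beta^p$.

Thus $z$ has finite order $\mu$. It follows that $\mu$ is prime to $b(b+1)$, and that $x$ acts on $\langle z\rangle$ as multiplication by $\beta\in(\Z/\mu\Z)^*$. As $\beta-1=1/b$ is a unit, $x$ centralizes no non-trivial element of $\langle z\rangle$, and $\langle z\rangle$ is the commutator subgroup of $\langle x,z\rangle$.

\noindent{\bf Step 2.} We show that $y$ normalizes $\langle x\rangle$. If $x$ has finite order, this is the first remark above. Suppose that $x$ has infinite order. The element $x^q$ normalizes the finite groups $\langle z\rangle$ and $\langle z'\rangle$, so a non-trivial power of $x$ commutes with $c$. Hence $i=j$, which forces $p=-q=\pm1$, and $y$ inverts $x$.

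\noindent{\bf Step 3.} By Step 2 we have $\langle x\rangle=\langle x'\rangle$, and $c=y^nx^{-k}$ normalizes this group. Therefore
\[
z^{-u}xz^u=z'^{uv}(c^{-1}xc)z'^{-uv}\in\langle x',z'\rangle.
\]
Since $z^{-u}xz^ux^{-1}=z^{u(\beta-1)}$ generates $\langle z\rangle$, we find $\langle x,z\rangle\subseteq\langle x',z'\rangle$. Taking commutator subgroups gives $\langle z\rangle\subseteq\langle z'\rangle$. These two groups have the same order, so they coincide, and $\langle z\rangle$ is normal in $\Gamma$.

Now $c$ lies in $\langle z\rangle$ and normalizes $\langle x\rangle$, so $cxc^{-1}x^{-1}\in\langle z\rangle\cap\langle x\rangle=\{1\}$. By Step 1, $c=1$. Hence $x$ and $y$ satisfy the relations of $G(k)$ in $\Gamma$, and the projection $\Gamma\to\Gamma/\langle z\rangle=G(k)$ splits. Moreover $z'^{uv}=z^{-u}$ has order $\mu$, so $v$ is prime to $\mu$. Finally $x^{q-p}$ is a commutator, so it acts trivially on the cyclic group $\langle z\rangle$. This means that $\mu$ divides $D$.
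\end{proof}

We single out the finite groups to which this applies. A \emph{marked group} is a finite group $G=\langle z\rangle\rtimes\langle x,y\rangle$, together with the elements $x,y,z$ and integers $p,q,n$ as above, such that:
\begin{itemize}
\item[i)] for some $k$, the relations \eqref{equation_base} present the subgroup $\langle x,y\rangle$ on the generators $x,y$;
\item[ii)] either $z=1$, or else $(p,q)=(1,-1)$, the order of $z$ is odd and $xzx^{-1}=z^{-1}$.
\end{itemize}
We denote by $m$ and $s$ the orders of $x$ and $z$, and we write $yzy^{-1}=z^r$. Note that $m$ is prime to $pq$ and that $y$ normalizes $\langle x\rangle$.

We call $k$ \emph{admissible} if it is as in i), and we call $b\geq1$ \emph{admissible} if
\[
b\equiv(s-1)/2\pmod{s|G|}.
\]
For such a $b$ the number $D/s$ is an integer prime to $s$: this is clear if $s=1$, and otherwise $D=2b+1\equiv s\pmod{s^2}$. So there are integers $v$ with
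\[
v\equiv0\pmod{D/s},\qquad 1+rv\equiv0\pmod s,
\]
and we call them \emph{admissible} too.

\begin{cor}\label{corollary_presentation}
If $G$ is a marked group and $k,b,v$ are admissible, then $\calP(k,b,v)$ is a presentation of $G$.
\end{cor}
\begin{proof}
The three relations hold in $G$, so $\Gamma$ maps onto $G$. By Proposition \ref{proposition_collapse} the order of $z$ in $\Gamma$ divides $s$, hence $|\Gamma|\leq|G|$.
\end{proof}

\section{Realization of algebraic 2--complexes}\label{section_realization}

In this section $G$ is a marked group such that \emph{$z$ maps to $1$ in every quaternionic factor of $\Q G$}. We first describe these factors.

\begin{lem}\label{lemma_factors}
Let $A$ be a quaternionic factor and let $e$ be the order of $x$ in $A$. Then $e\geq3$ and
\[
A=\Q(x)\oplus\Q(x)y,\qquad yxy^{-1}=x^{-1},\qquad y^2=-1,
\]
where $\Q(x)$ is the $e$--th cyclotomic field. The integer $e$ divides neither $q$ nor $d$, and different quaternionic factors have different values of $e$.
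\end{lem}
\begin{proof}
The division algebra $A$ is generated by $x$ and $y$, so these do not commute and $e\geq3$. The element $yxy^{-1}$ is a power of $x$ different from $x$, with the same minimal polynomial over the centre. Hence it is $x^{-1}$. Then $y^2$ is a central root of unity and $y\neq\pm1$, so $y^2=-1$. This gives the description of $A$, and shows that $e$ determines the kernel of $\Q G\to A$.

Since $e$ divides $m$, it is prime to $q$. The relation $yx^py^{-1}=x^q$ shows that $e$ divides $p+q$. If it also divided $q-p$, it would divide $2$.
\end{proof}

The following is the main result of the first part.

\begin{theorem}\label{theorem_realization}
Let $C'$ be an algebraic $2$--complex over $G$ with $\chi(C')=1$. There is an admissible $b$ with the following property. If $k$ and $v_0$ are admissible and there is a simple local equivalence $C(\calP(k,b,v_0))\to C'$, then $C(\calP(k,b,v))$ is equivalent to $C'$ for some admissible $v$.
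\end{theorem}
\begin{proof}
Let $J'$, $V$, $\bH$ and $U$ be attached to $C'$ as in Section \ref{section_local}. For each quaternionic factor $A$, we use \eqref{equation_rational} to identify the $A$--isotypic part of $V$ with $A$, on which $\bH_A$ acts by right multiplication. For $\ell\notin S$, every $\Lambda_\ell$--lattice is the direct sum of its components over the matrix rings of which $\Lambda_\ell$ is the product. We call these rings the \emph{blocks} of $\Lambda_\ell$.

\noindent{\bf Step 1.} We choose $b$. For each quaternionic $A$, with $e$ as in Lemma \ref{lemma_factors}, take a prime $\ell=\ell_A\notin S$ such that $\ell\equiv1\pmod e$ and the $A$--part of $J'_\ell$ is the image of $\Lambda_\ell$ in $\Q_\ell\otimes A$. The last condition excludes only finitely many primes, so we can take the $\ell_A$ distinct. Let $\zeta\in\Z_\ell$ be a primitive $e$--th root of unity. The assignment
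\begin{equation}\label{equation_block}
x\longmapsto\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix},\qquad
y\longmapsto\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad z\longmapsto1
\end{equation}
identifies a completion $A_{\mathfrak l}$ with $\Mat_2(\Q_\ell)$, and a block of $\Lambda_\ell$ with $\calO=\Mat_2(\Z_\ell)$. We have $J'_{\mathfrak l}=\calO$. Let $\nu=\nu_A$ be given by Proposition \ref{proposition_horocycle} for $U_A$.

Since $\zeta-1$ is a unit, the Chinese remainder theorem gives an admissible $b$ such that, for each quaternionic $A$, the number $b\zeta-(b+1)$ has $\ell$--adic valuation exactly $\nu$. Then $\ell$ does not divide $b(b+1)$, and $(b+1)/b\equiv\zeta\pmod\ell$. As $e$ does not divide $d$, the prime $\ell$ does not divide $D$.

Put $\alpha=bx-(b+1)\in\Lambda$. Distinct $m$--th roots of unity remain distinct in characteristic $\ell$. Hence in the block \eqref{equation_block} we have
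\[
\calO\alpha=\calO\delta,\qquad\delta=\diag(\ell^\nu,1).
\]
In any other block of $\Lambda_\ell$ belonging to a quaternionic factor, $\zeta$ is not an eigenvalue of $x$ by Lemma \ref{lemma_factors}, so $\alpha$ is a unit.

\noindent{\bf Step 2.} We compare the complexes $C(v)=C(\calP(k,b,v))$ for different $v$. Let $f:C(v_0)\to C'$ be a simple local equivalence. The integer $M=(b+1)^m-b^m$ is a multiple of $\alpha$ in $\Z\langle x\rangle$, so $\alpha^{-1}\in M^{-1}\Lambda$. Let $W$ be the largest divisor of $DM$ prime to all the $\ell_A$. It is a multiple of $D$, so
\[
v=v_0+sWt
\]
is admissible for every integer $t$.

Denote by $\sigma_1,\sigma_2,\sigma_3$ the $2$--cells of $C(v)$ and by $\sigma_x,\sigma_y,\sigma_z$ its $1$--cells. Let $\Theta=1+z+\cdots+z^{s-1}$, a central element of $\Lambda$. Fox calculus gives $\Theta\,\partial\sigma_2=\alpha\Theta\sigma_z$. It also shows that the only change in the boundary maps on passing from $v_0$ to $v$ is the addition of $uWt\,y\Theta\sigma_z$ to $\partial\sigma_3$. So we obtain a chain map $f_t:\Q\otimes C(v)\to\Q\otimes C(v_0)$ by fixing the other cells and setting
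\[
f_t(\sigma_3)=\sigma_3+uWt\,y\alpha^{-1}\Theta\sigma_2.
\]
The denominators of $W\alpha^{-1}$ involve only the primes $\ell_A$. Hence $f_t$ is a simple local equivalence, and it is an isomorphism over $\Lambda_\ell$ for every prime $\ell$ different from the $\ell_A$. It is also an isomorphism over each block in which $\alpha$ is a unit.

Put $L(t)=L(f\circ f_t)$. We have shown that, for quaternionic $A$, the component of $L(t)$ at a block belonging to $A$ does not depend on $t$, unless the block is \eqref{equation_block}.

\noindent{\bf Step 3.} We compute the remaining component. Over $\calO$ the element $x-1$ is a unit, so a $1$--cycle is determined by its coefficients of $\sigma_y$ and $\sigma_z$. In these two coordinates
\[
\partial\sigma_1=(1-x^q,\,0),\qquad\partial\sigma_2=(0,\,\alpha),\qquad\partial\sigma_3=(*,\,u(1+vy)).
\]
The elements $1-x^q$ and $u$ are units of $\calO$, and $\alpha$ is not a zero divisor. Therefore taking the coefficient of $\sigma_3$ identifies $J(C(v))_{\mathfrak l}$ with the left ideal
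\[
\{\lambda\in\calO~|~\lambda(1+vy)\in\calO\delta\}.
\]
Now $\calO\delta$ consists of the matrices whose first column is divisible by $\ell^\nu$, and $1+vy$ has the same first column as $E(v)$. So this ideal is $\calO\delta E(-v)$. The map $f_t$ preserves the coefficient of $\sigma_3$. Hence there is $a\in\GL_2(\Q_\ell)$, determined by $f$ and independent of $t$, such that
\[
L(t)_{\mathfrak l}=\calO\delta E(-v)a.
\]

\noindent{\bf Step 4.} We choose $t$. By Lemma \ref{lemma_index} there is $h\in\bH(\Ad)$, trivial at the primes of $S$, which carries each completion of $J'$ to that of $L(0)$. At $\mathfrak l$ this means that $h_{\mathfrak l}=g\delta E(-v_0)a$ for some $g\in\GL_2(\Z_\ell)$. Since $\delta E(\xi)\delta^{-1}=E(\ell^{-\nu}\xi)$, Steps 2 and 3 show that
\[
h_A(t)=g\,E(-\ell^{-\nu}sWt)\,g^{-1}h_A
\]
carries the $A$--part of $J'$ to the $A$--part of $L(t)$ at every prime outside $S$.

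The integer $sW$ is an $\ell$--adic unit. By Proposition \ref{proposition_horocycle}, the set of $t\in\Z_\ell$ with $h_A(t)\in U_A\bH_A(\Q)$ is non-empty, and it is clearly open. As the primes $\ell_A$ are distinct, some integer $t$ lies in all these sets. For this $t$ take the components $h_A(t)$ at the quaternionic factors, and at the other factors take the components given by Lemma \ref{lemma_index} for the simple local equivalence $f\circ f_t$. The resulting element of $\bH(\Ad)$ satisfies the hypotheses of Proposition \ref{proposition_criterion} for $f\circ f_t$. So $C(v)$ is equivalent to $C'$.
\end{proof}

\section{The metacyclic group family}\label{section_metacyclic}

Let $G$ be a finite metacyclic group. Choose $x$ of order $m$ generating a normal subgroup of index $n$, and $y$ generating the quotient. Changing the generator of $\langle x\rangle$ if necessary, we have
\[
yxy^{-1}=x^{i},\qquad y^n=x^{k_0},
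\]
with $k_0$ a positive divisor of $m$. Let $d=\gcd(m,i-1)$. Choose $p>0$ prime to $|G|$ with $p(i-1)\equiv d\pmod m$, and put $q=p+d$. Then $p$ and $q$ are coprime, and $q\equiv pi\pmod m$. So the group $G(k)$ of \eqref{equation_base} maps onto $G$ whenever $k\equiv k_0\pmod m$. The next lemma is essentially contained in \cite{Wam} and \cite{Bey}.

\begin{lem}\label{lemma_covering}
Let $k\equiv k_0\pmod m$ be prime to $p$. Then the order of $x$ in $G(k)$ divides both $kd$ and $q^n-p^n$, and the kernel of $G(k)\to G$ is $\langle x^m\rangle$. For $k=k_0$ this kernel is central, and it is trivial if $H_2(G;\Z)=0$.
\end{lem}
\begin{proof}
In $G(k)$ the element $y$ centralizes $x^k$ and conjugates $x^p$ to $x^q$. So $x^{kd}=1$ and $yxy^{-1}\in\langle x\rangle$. Since $y^n$ commutes with $x$, we get $x^{p^n}=x^{q^n}$. Thus $\langle x\rangle$ is a finite normal subgroup of index $n$, and the kernel is $\langle x^m\rangle$.

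For $k=k_0$ the element $x^m$ is a power of the central element $x^{k_0}$, and also of the commutator $x^d$. By the five term exact sequence, a central kernel contained in the commutator subgroup is a quotient of $H_2(G;\Z)$.
\end{proof}

If the Schur multiplier is not trivial, the auxiliary generator is not needed. It is enough to vary one exponent, as in Metzler's examples \cite{Met}.

\begin{pro}\label{proposition_chi_two}
Every algebraic $2$--complex $C'$ over $G$ with $\chi(C')=2$ is realizable.
\end{pro}
\begin{proof}
Let $\calQ$ be the presentation \eqref{equation_base} of $G(k_0)$. By Lemma \ref{lemma_covering}, the module $N=\langle x^m\rangle$ has trivial action and its order involves only primes of $S$. So $\calQ\cup x^{mj}$ presents $G$ for every $j$ prime to $|G|$.

Take a local equivalence $C(\calQ\cup x^m)\to C'$, and write its torsion as $-[w]$. We have $w[x^m]=\epsilon(w)[x^m]=[x^{mj}]$ for some integer $j$ prime to $|G|$. By Lemma \ref{lemma_relator} there is a simple local equivalence $C(\calQ\cup x^{mj})\to C'$, and Corollary \ref{corollary_browning} applies.
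\end{proof}

\begin{pro}\label{proposition_chi_one}
Every algebraic $2$--complex $C'$ over $G$ with $\chi(C')=1$ is realizable.
\end{pro}
\begin{proof}
The existence of $C'$ implies $H_2(G;\Z)=0$. By Lemma \ref{lemma_covering}, $G$ is a marked group with $z=1$, and $k_0$ is admissible. Let $b$ be given by Theorem \ref{theorem_realization}; it is a multiple of $|G|$, and $v_0=0$ is admissible. We have to find an admissible $k$ and a simple local equivalence $C(\calP(k,b,0))\to C'$.

Let $\calQ$ consist of the generators $x,y,z$ and of the first two relators, and let $B$ and $N$ be as in Section \ref{section_preliminaries}. Put $\rho_k=z^ux^ky^{-n}$, so that $\calP(k,b,0)=\calQ\cup\rho_k$. Take a local equivalence $C(\calP(k_0,b,0))\to C'$ and write its torsion as $-[w]$. By Lemma \ref{lemma_index} we may assume $\epsilon(w)=1$.

The second relator gives $(bx-(b+1))[z]=0$. The coefficient is congruent to $-1$ modulo $|G|$, hence it is a unit of $\Lambda_S$, and $[z]=0$ in $N_S$. The class $[x^m]$ is fixed by $x$ and satisfies $py[x^m]=q[x^m]$. So $R[x^m]$ is a submodule of $N_S$, and it is killed by $q^n-p^n$. It is therefore a finite cyclic group generated by $[x^m]$, whose order involves only primes of $S$.

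Consider the quotient of $B$ by the normal closure of $z$ and $x^m$. In it $\langle x\rangle$ is normal, contains the commutator subgroup, and embeds in $G$. So the kernel of the map from this quotient to $G$ is central. This says that $G$ acts trivially on $N_S/R[x^m]$. Hence
\[
w[\rho_{k_0}]=[\rho_{k_0}]+t[x^m]=[\rho_k]\quad\textrm{in }N_S,\qquad k=k_0+mt,
\]
for some integer $t$. We may change $t$ by multiples of the order of $[x^m]$ in $N_S$. So we can assume that $k$ is divisible by no prime outside $S$ which divides $p(q^n-p^n)$. In particular $k$ is prime to $p$.

By Lemma \ref{lemma_covering}, the kernel of $G(k)\to G$ is cyclic and its order involves only primes of $S$. It is a quotient of $N/\Lambda[\rho_k]$, while $[\rho_k]=w[\rho_{k_0}]$ generates $N_S$. So the kernel is trivial, and $k$ is admissible. Lemma \ref{lemma_relator} now gives the required simple local equivalence.
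\end{proof}

\begin{theorem}\label{theorem_metacyclic}
Every algebraic $2$--complex over a finite metacyclic group is realizable. Hence every finite metacyclic group has the D(2) property.
\end{theorem}
\begin{proof}
The cases $\chi=1$ and $\chi=2$ are Propositions \ref{proposition_chi_one} and \ref{proposition_chi_two}. The proof of the latter exhibits a presentation with $\chi=2$, so the cases $\chi>2$ follow from Corollary \ref{corollary_browning}.
\end{proof}

\section{The groups of period four}\label{section_period_four}

A finite group of period four is the direct product of a cyclic group $\Cy_t$, of coprime order, and one of the following groups (see \cite{Mil1} and \cite{Nic1}):
\begin{itemize}
\item[i)] a metacyclic group;
\item[ii)] a binary tetrahedral, octahedral or icosahedral group, or a generalized binary tetrahedral group $\Pol'_{8\cdot3^j}$;
\item[iii)] a group $\Pol''_{48r}$, with $r\geq3$ odd;
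\item[iv)] a group $\Qua(8a,s_1,s_2)$, with $8a$, $s_1$, $s_2$ pairwise coprime.
\end{itemize}
The group $\Pol''_{48r}$ is the fibre product, over the symmetric group on three letters, of the binary octahedral group and the dihedral group of order $6r$. The group $\Qua(8a,s_1,s_2)$ is the semidirect product of a cyclic group $\langle z\rangle=\Cy_{s_1}\times\Cy_{s_2}$ by
\[
\Qua_{8a}=\langle x,y~|~yxy^{-1}=x^{-1},\ y^2=x^{2a}\rangle,
\]
where $x$ inverts $z$, while $y$ inverts $\Cy_{s_1}$ and centralizes $\Cy_{s_2}$.

For odd $a$, the group $\Qua(8a,s_1,s_2)$ depends symmetrically on $a,s_1,s_2$, and it is a quaternion group if at most one of them is greater than $1$. We call $\Qua(8a,s_1,s_2)\times\Cy_t$ \emph{exceptional} if $a$ is odd and at least two of $a,s_1,s_2$ are greater than $1$.

\subsection{Milnor's groups with $a$ even}

For these groups the generator $z$ is no longer trivial, but it is still invisible in the quaternionic factors.

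\begin{pro}\label{proposition_milnor}
If $a$ is even and $t$ is prime to $8as_1s_2$, then $G=\Qua(8a,s_1,s_2)\times\Cy_t$ has the D(2) property.
\end{pro}
\begin{proof}
Replace $y$ by its product with a generator of $\Cy_t$. Then $\langle x,y\rangle=\Qua_{8a}\times\Cy_t$ is presented by $yxy^{-1}=x^{-1}$ and $y^{2t}=x^{2a}$. So $G$ is a marked group with $(p,q)=(1,-1)$ and $n=2t$.

Suppose that $z\neq1$ in a quaternionic factor $A$. Since $z$ has odd order and is inverted by $x$, these two elements do not commute in $A$. So they generate $A$ over its centre, and $x^2$ is central. As $x\neq\pm1$, we get $x^2=-1$. In the same way, $y$ inverts $x$, so $y^2=-1$. But then $-1=y^{2t}=x^{2a}=1$, since $t$ is odd and $a$ is even. This contradiction shows that the hypothesis of Section \ref{section_realization} holds.

By Lemma \ref{lemma_period_four} and Theorem \ref{theorem_realization}, every algebraic $2$--complex with $\chi=1$ is realizable. The others are realizable by Corollaries \ref{corollary_presentation} and \ref{corollary_browning}.
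\end{proof}

\subsection{The polyhedral families}

Here we use three results from \cite{Nic1}, all stated in its introduction. A group $G$ of period four has the D(2) property if it has a balanced presentation and at most two simple factors of $\mathbb RG$ are isomorphic to Hamilton's quaternions. The second condition holds for the groups in ii) and iii) and their products with $\Cy_t$. Finally, the groups in ii) and their products with $\Cy_t$ have the D(2) property. So only the following is left.

\begin{lem}\label{lemma_octahedral}
Let $r=2i+1$, let $t$ be prime to $6r$, and let $j$ be the integer with $4j+9=\pm t$. Then $G=\Pol''_{48r}\times\Cy_t$ has the balanced presentation
\[
\langle X,Y~|~X^2=Y^4,\ X(XY)^{3i}X^{-1}=X^{2j}(XY)^{3i+3}\rangle.
\]
\end{lem}
\begin{proof}
In the binary octahedral group choose generators $x_0,y_0$ with $x_0^2=y_0^4=-1$ and $(x_0y_0)^3=\pm1$. Changing the sign of $x_0$, we may assume that $(x_0y_0)^3=(-1)^j$. In the dihedral group choose reflections $x_1,y_1$, with the same images as $x_0,y_0$ in the symmetric group on three letters, whose product has order $3r$. Let $g$ generate $\Cy_t$, and put
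\[
X=(x_0,x_1,g^2),\qquad Y=(y_0,y_1,g).
\]
Then $X^2=Y^4=(-1,1,g^4)$ generates a central subgroup of order $2t$, and
\[
X(XY)^{3i}X^{-1}(XY)^{-3i-3}=((-1)^j,1,g^{-9})=X^{2j}.
\]
The elements $X^2$ and $(XY)^3$ generate the kernel of the map from $G$ onto the octahedral group, so $X$ and $Y$ generate $G$. Thus the presented group $\Gamma$ maps onto $G$.

The element $X^2$ is central in $\Gamma$. In $\Gamma/\langle X^2\rangle$ the involution $X$ conjugates $Z^i$ to $Z^{i+1}$, where $Z=(XY)^3$. Hence $Z^r=1$ and $X$ inverts $Z$. So $\langle Z\rangle$ is normal, and the quotient by it is the $(2,4,3)$ triangle group, of order $24$. It follows that $|\Gamma/\langle X^2\rangle|\leq24r=|G/\langle X^2\rangle|$, so the kernel $K$ of $\Gamma\to G$ is central.

Since $G$ has periodic cohomology, $H_2(G;\Z)=0$. By the five term exact sequence, $K$ is the kernel of $H_1(\Gamma;\Z)\to H_1(G;\Z)$. The first group has order $|8j+18|=2t$ and the second maps onto $\Cy_2\times\Cy_t$. Hence $K$ is trivial.
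\end{proof}

\subsection{Space forms and Poincar\'e complexes}

We can now collect the cases.

\begin{theorem}\label{theorem_period_four}
Every finite group of period four which is not exceptional has the D(2) property.
\end{theorem}
\begin{proof}
The product of a metacyclic group and a cyclic group of coprime order is metacyclic. So Theorem \ref{theorem_metacyclic} covers i), and also the non-exceptional groups in iv) with $a$ odd. The groups in iv) with $a$ even are covered by Proposition \ref{proposition_milnor}. The cases ii) and iii) follow from \cite{Nic1} and Lemma \ref{lemma_octahedral}.
\end{proof}

An exceptional group is still a marked group. By Corollaries \ref{corollary_presentation} and \ref{corollary_browning}, all its algebraic $2$--complexes with $\chi\geq2$ are realizable. However it has quaternionic factors in which $z\neq1$, so Theorem \ref{theorem_realization} does not apply, and the case $\chi=1$ remains open.

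\begin{cor}\label{corollary_space_forms}
The fundamental group of every three--dimensional spherical space form has the D(2) property.
\end{cor}
\begin{proof}
These groups have period four, and by Hopf's classification (see \cite{Mil1}) none of them is exceptional.
\end{proof}

For the quaternion groups we obtain representatives of all homotopy types. The second assertion below was also conjectured in \cite{HN}.

\begin{cor}\label{corollary_quaternion}
Let $n\geq2$. Every D(2) complex with fundamental group $\Qua_{4n}$, and in particular every finite $2$--complex with this group, is homotopy equivalent to the wedge of finitely many $2$--spheres and the complex of a presentation
\[
\langle x,y,z~|~yxy^{-1}=x^{-1},\ xz^bx^{-1}=z^{b+1},\ y^2=z^{b(b+1)}\,yz^{b(b+1)v}y^{-1}\,x^n\rangle,
\]
with $b\geq1$ and $v$ a multiple of $2b+1$. For every $n\geq6$ the group $\Qua_{4n}$ has balanced presentations whose complexes are not homotopy equivalent.
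\end{cor}
\begin{proof}
The standard presentation makes $\Qua_{4n}$ a marked group with $z=1$ and $(p,q)=(1,-1)$, for which $u=b(b+1)$ and $D=2b+1$. The first assertion follows from Lemma \ref{lemma_period_four}, Theorem \ref{theorem_realization} and the proof of Corollary \ref{corollary_browning}. For $n\geq6$ there are at least two homotopy types of D(2) complexes with group $\Qua_{4n}$ and Euler characteristic $1$ \cite[Theorem A]{Nic2}, and this gives the second.
\end{proof}

Our last consequence concerns the question, arising from \cite{Wal2}, of whether a finite Poincar\'e $3$--complex can be built with a single top cell.

\begin{cor}
A finite Poincar\'e $3$--complex whose fundamental group is finite and not exceptional is homotopy equivalent to a finite $3$--complex with exactly one $3$--cell.
\end{cor}
\begin{proof}
The fundamental group has period four. By \cite{Wal2} the complex is homotopy equivalent to $K\cup e^3$, where $K$ is a D(2) complex with the same fundamental group. By Theorem \ref{theorem_period_four} we may take $K$ to be a finite $2$--complex.
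\end{proof}

\end{document}
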